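\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\mov}{\operatorname{mov}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Stochastic $k$-Server: A Constant Approximation in Every Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the stochastic $k$-server problem, requests are drawn independently from known distributions $P_1,\ldots,P_T$, and the goal is to approximate the expected cost of the optimal online algorithm. Dehghani, Ehsani, Hajiaghayi, Liaghat, and Seddighin gave a $3$-approximation on the line and an $O(\log n)$-approximation in metrics of size $n$. Whether a constant factor is possible in general metrics has remained open.

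We give a deterministic polynomial-time $O(1)$-approximation in every metric. We first prove a structural fact about moving points: the total size of all large-factor changes in their nearest-neighbor distances is at most a constant times the distance they travel. We then use this fact to round any sequence of fractional configurations to integral ones, with exactly $k$ servers and with constant loss in both movement and service cost. No tree embedding is involved.

As consequences, we obtain constant approximations for the stochastic Uber problem and for $k$-median with mobile centers over any number of time steps.
\end{abstract}

\section{Introduction}

The $k$-server problem of Manasse, McGeoch, and Sleator~\cite{MMS} asks us to serve an online sequence of requests in a metric $\M$. Each request is a point that one of $k$ servers has to visit, and we pay the total distance traveled. The classical benchmark is the offline optimum. Against it, deterministic algorithms cannot beat the ratio $k$~\cite{MMS}. The work function algorithm achieves $2k-1$~\cite{KP} and, by a recent result, $k$~\cite{CKZ}. For randomized algorithms, the lower bound $\Omega(\log^2 k)$~\cite{BCR} is matched in a recent preprint~\cite{OAI1}.

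When the request distributions are known, the optimal online algorithm is a more informative benchmark, and the difficulty becomes computational. Cogill and Lall~\cite{CL} showed that for i.i.d.\ requests it is enough to keep the servers at a $k$-median solution. Dehghani \textit{et al.}~\cite{DEHLS} allowed the distribution to change with time. They obtained a $3$-approximation on the line and the circle, and an $O(\log n)$-approximation in general metrics. The logarithm comes from embedding the metric into trees~\cite{FRT}.

Deng, Li, and Rabani~\cite{DLR} studied the underlying clustering problem and stated a constant approximation for stochastic $k$-server as an open problem. To our knowledge $O(\log n)$ is still the best polynomial-time guarantee; see the recent account in~\cite{KLNP}. In this paper we resolve the problem.

\subsection{The Stochastic Model}

We follow~\cite{DEHLS}. The input consists of an $n$-point metric $(\M,d)$, the number $k$, and distributions $P_1,\ldots,P_T$ on $\M$, all given by rational numbers. At time $t$ a request $r_t\sim P_t$ is drawn independently of the past, and it must be served before $r_{t+1}$ is revealed. The initial positions of the servers may be chosen by the algorithm or prescribed in the input; our results cover both conventions.

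We write $\OPT$ for the least expected cost of an online algorithm. An algorithm is an \textit{$\alpha$-approximation} if its expected cost is at most $\alpha\OPT$, with no additive term. Polynomial time means polynomial in $k$ and the input length.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time $O(1)$-approximation online algorithm for the stochastic $k$-server problem in general metrics. The constant is absolute.
\end{theorem}

This is best possible up to the value of the constant. Indeed, the case $T=1$ with a free start is $k$-median~\cite{DEHLS}, which is APX-hard~\cite{JMS}.

Like that of~\cite{DEHLS}, our algorithm computes a \textit{schedule} $B_0,\ldots,B_T$ of server positions in advance by rounding a linear program. What is new is the rounding. Below, $\mov$ is the movement cost of a schedule and $\Ball(v,u)$ is the closed ball of radius $u$ around $v$. Formal definitions are in Section~\ref{sec:prelim}.

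\begin{theorem}\label{thm:round}
There is an absolute constant $C\ge1$ with the following property. Given a rational fractional schedule $y=\langle y_0,\ldots,y_T\rangle$, one can list, in deterministic polynomial time, a probability distribution over integral schedules $B$ such that
\begin{enumerate}
\item $\E[\mov(B)]\le C\mov(y)$;
\item for all times $t$, points $v$, and radii $u\ge0$,
\[
\Pr[d(v,B_t)>Cu]\le 10\,\bigl(1-y_t(\Ball(v,u))\bigr)^+;
\]
\item if $y_0$ is integral, then $B_0=y_0$.
\end{enumerate}
\end{theorem}

It is easy to round a schedule by flow integrality if, at every time, the mass near each well-served point sits on a single point. The obstacle is that concentrating the mass, and reconcentrating it as it moves, costs movement. One moving server can disturb clusters at many distance scales at once, so a direct charging argument loses a factor for every scale. Our key structural result, Lemma~\ref{lem:isolation}, shows that all scales together cost only a constant factor. With it we round in two stages, first to a half-integral schedule and then to an integral one.

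In the \textit{stochastic Uber problem}~\cite{DEHLS}, the independent requests are source--destination pairs, and a server must visit the source and then the destination.

\begin{corollary}\label{cor:uber}
The stochastic Uber problem has a deterministic polynomial-time $O(1)$-approximation in general metrics.
\end{corollary}
\begin{proof}
We use the reduction of~\cite{DEHLS}. Run Theorem~\ref{thm:main} on the sources, and add a round trip from each source to its destination. The Uber optimum is at least the $k$-server optimum for the sources, since a $k$-server algorithm can sample the destinations itself. It is also at least the expected total length of the rides. So the ratio grows by at most $2$.
\end{proof}

Theorem~\ref{thm:round} does not refer to the distributions, so it also handles arbitrary client weights.

\begin{corollary}\label{cor:median}
Given any $T$, any $\beta\ge0$, and any weights $\omega_t(v)\ge0$, one can find in deterministic polynomial time an integral schedule that minimizes $\beta\mov(B)+\sum_{t,v}\omega_t(v)\,d(v,B_t)$ within an absolute constant factor.
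\end{corollary}

We note two limits of these results. Our constant is very large and we do not optimize it, so the factor $3$ on the line and circle is not improved. Also, the flow rounding uses the whole schedule in advance. We therefore do not obtain a constant for the correlated setting of~\cite{DEHLS}, where the fractional solution depends on the requests. That question remains open.

\subsection{Further Related Work}

The work closest to ours is that of Deng, Li, and Rabani~\cite{DLR}, who also round a linear program for mobile centers through a flow network. They allow ordered objectives and time-dependent facility sets, which we do not consider. Their factor is constant for two time steps, but for three or more it grows linearly with the movement weight $\beta$. This is why it gives no constant for stochastic $k$-server.

Online rounding of fractional $k$-server algorithms is known on the line~\cite{DEHLS} and on hierarchically separated trees~\cite{BBMN}; see the discussion in~\cite{CC}. The $O(\log^2k)$-competitive algorithm of~\cite{OAI1} applies to stochastic inputs, but its efficient version~\cite{OAI2} has an additive term that is not claimed to be polynomially bounded. For i.i.d.\ requests, the ratio against the offline optimum was recently shown to be $\Theta(\log k)$~\cite{KLNP,Chr}. Hence a constant is impossible for that benchmark.

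Several of our ingredients have well-known antecedents. Passing through a half-integral solution goes back to the $k$-median algorithm of Charikar, Guha, Tardos, and Shmoys~\cite{CGTS}. Assigning each point a radius determined by the nearby mass is in the spirit of Mettu and Plaxton~\cite{MP}. Heavy balls are maintained under motion in the dynamic embeddings of~\cite{Lee,OAI1}. Buchbinder, Levin, and Yang~\cite{BLY} round changing fractional clusterings, using extra centers and losing a logarithm of the aspect ratio in recourse.

\section{Preliminaries}\label{sec:prelim}

A \textit{fractional configuration} is a function $y:\M\to\mathbb{R}_{\ge0}$ of total mass $k$. It is \textit{integral} if all its values are integers, and \textit{half-integral} if they are multiples of $1/2$. We view an integral configuration $B$ as a multiset, and $d(v,B)$ is the distance from $v$ to its nearest element. For two configurations, $d(y,y')$ is the minimum cost of transporting one to the other.

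A \textit{schedule} is a sequence $y=\langle y_0,\ldots,y_T\rangle$ of configurations, and $\mov(y)=\sum_{t=1}^T d(y_{t-1},y_t)$. An integral schedule $B$ defines a \textit{non-adaptive} algorithm: at time $t$ it moves to $B_t$ and serves $r_t$ by a round trip of the nearest server. Its expected cost is
\begin{equation}\label{eq:cost}
\mov(B)+2\sum_{t=1}^T\sum_r P_t(r)\,d(r,B_t).
\end{equation}

For $1\le b\le\min(2,k)$, the least cost of gathering mass $b$ at a point $v$ is obtained by taking the nearest mass. It equals
\[
c^b(v,y)=\int_0^\infty\bigl(b-y(\Ball(v,u))\bigr)^+\,du .
\]
We use three facts, writing $c(v)$ for $c^b(v,y)$:
\begin{align}
&|c(v)-c(v')|\le 2\,d(v,v'),\label{eq:lip}\\
&y(\Ball(v,u))\ge b\ \Longrightarrow\ c(v)\le bu,\label{eq:upper}\\
&y(\Ball(v,100\,c(v)))\ge b-0.01.\label{eq:markov}
\end{align}
The first follows from $\Ball(v,u)\subseteq\Ball(v',u+d(v,v'))$. The other two hold because the integrand is non-increasing and at most $b$. If $c(v)=0$, then $y(v)\ge b$, since $\M$ is finite.

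A \textit{particle system} is a finite set of particles $p$ with masses $w(p)>0$ summing to $k$, and with positions $x_0(p),\ldots,x_T(p)\in\M$. Its \textit{length} is
\[
\ell=\sum_p w(p)\sum_{t=1}^T d(x_{t-1}(p),x_t(p)).
\]
It induces a schedule $y$ with $\mov(y)\le\ell$. Conversely, decomposing the optimal transports of a schedule $y$ into paths gives a system of polynomial size that induces $y$ and has length $\mov(y)$. If $y$ is half-integral, we can take $2k$ particles of mass $1/2$.

Whenever a particle system and a value of $b$ are fixed, we write $c_t(v)=c^b(v,y_t)$. All constants hidden by $O(\cdot)$ and $\Theta(\cdot)$ are absolute.

\section{Structural Characterization}

In this section we bound how much the local scale around moving particles can fluctuate. We first treat unweighted points, which we call \textit{walkers}, and then pass to particle systems by sampling.

\subsection{Isolating a Walker Requires Movement}

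\begin{lemma}\label{lem:isolation}
Let at least two walkers move in $\M$ at times $0,\ldots,T$, traveling a total distance $\ell$. Let $R_i(t)$ be the distance at time $t$ from walker $i$ to the nearest other walker. Let $\mathcal{E}$ be a set of triples $(i,s,t)$ with $s<t$ and $R_i(t)>100R_i(s)$, such that the intervals $[s,t)$ of triples with the same $i$ are disjoint. Then
\[
\sum_{(i,s,t)\in\mathcal{E}}R_i(t)\le300\,\ell .
\]
\end{lemma}

The idea is that each triple puts a token on a walker leaving $i$, and the token collects the distance traveled. When several tokens ride one walker, only the one of smallest scale collects. Once it has collected enough, the others may either stay where they are or jump back to the walker that it left behind. One of these choices undoes nearly half of the trip, so the uncollected distance can be repaid.

\begin{proof}
Embed $\M$ isometrically in $\ell_\infty^n$ and interpolate the motion linearly. Time is now continuous and the distances traveled are unchanged. For $e=(i_e,s_e,t_e)\in\mathcal{E}$, call $i_e$ the \textit{owner} of $e$, and let $q_e$ be its position at time $s_e$. Let $\delta_e$ be the integer power of $2$ with
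\[
R_{i_e}(t_e)/100\le\delta_e<R_{i_e}(t_e)/50 .
\]
Thus some other walker is within $\delta_e$ of the owner at time $s_e$, and none is within $50\delta_e$ of it at time $t_e$.

The triples whose owner travels at least $\delta_e$ during $[s_e,t_e]$ satisfy $\sum\delta_e\le\ell$, and we discard them. For the others, the owner stays within $\delta_e$ of $q_e$ during $[s_e,t_e]$. Split them into six classes according to $\log_2\delta_e$ modulo $6$. It suffices to prove $\sum\delta_e\le\ell/5$ in each class, since $100(1+6/5)\le300$.

Fix a class. Two of its values $\delta_e$ are either equal or differ by a factor of at least $64$. Order the triples by $\delta_e$, breaking ties arbitrarily. The words ``smaller'' and ``larger'' refer to this order.

\medskip\noindent\textbf{The tokens.}
Let $s'_e<t_e$ be the last time in $[s_e,t_e]$ at which a walker other than the owner is within $3\delta_e$ of $q_e$. During $[s'_e,t_e]$, all other walkers are at distance at least $3\delta_e$ from $q_e$, and so at least $2\delta_e$ from the owner. At time $s'_e$ we place a token $e$, with a counter set to $0$, on a walker at distance exactly $3\delta_e$ from $q_e$.

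Tokens are kept in \textit{piles}, each riding on a walker. A new token forms its own pile. The smallest token of a pile is its \textit{top}, and the others are \textit{buried}. The \textit{burial point} of a token is its position when it last ceased to be a top. We apply the following instantaneous rules one at a time, with priority to the first.
\begin{itemize}
\item \textbf{Retire.} If a top $e$ has counter at least $20\delta_e$, remove it. If its pile is still nonempty, let $f$ be the new top. The pile either stays or jumps to the owner of $e$, whichever is closer to the burial point of $f$. The distance from that point to the chosen position is added to the counter of $f$. We call this amount the \textit{gift} of $e$.
\item \textbf{Merge.} If a walker carries two piles, merge them.
\end{itemize}
Time advances only when no rule applies. While it does, the counter of each top grows by the distance that its walker travels. There are finitely many instantaneous steps, so the process is well defined. By construction,
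\begin{equation}\label{eq:counter}
\parbox{0.85\textwidth}{between any two moments at which a token is a top, its displacement is at most the increase of its counter.}
\end{equation}

\medskip\noindent\textbf{Invariants.}
The \textit{predecessor} of a buried token is the next smaller token in its pile. It can be replaced only in a merge, and then by a larger token. The burial ends when the predecessor retires. We claim the following for every token $e$.
\begin{itemize}
\item[(a)] As long as $e$ exists, the time is less than $t_e$, and $e$ is within $24\delta_e$ of $q_e$.
\item[(b)] During a burial, including the jump that may end it, $e$ stays within $\delta_e$ of its burial point. When a token $g$ becomes its predecessor, $e$ is within $\delta_g$ of its burial point.
\end{itemize}

First, two tokens $e\ne f$ with $\delta_e=\delta_f=\delta$ cannot share a walker at a moment when both satisfy (a). Otherwise their intervals $[s,t)$ intersect, so their owners differ, and $d(q_e,q_f)\le48\delta$. At time $\min(t_e,t_f)$ the two owners would be within $50\delta$ of each other, which is impossible.

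We prove the claim by induction on the order of the tokens and, for a fixed token $e$, on the merges in which it takes part. So assume that (a) holds for all smaller tokens, and that it held for $e$ at all its merges so far.

Let $g_1,\ldots,g_h$ be the successive predecessors of $e$ so far in a burial. Consecutive tokens in the list $g_1,\ldots,g_h,e$ have shared a walker at a merge. Hence the values $\delta$ grow by a factor of at least $64$ at each step of the list. While $g_j$ is the predecessor, $e$ stays within $24\delta_{g_j}$ of $q_{g_j}$, and so it is displaced by at most $48\delta_{g_j}$. This includes a jump to the owner of $g_j$. Since $48\sum_{j\ge1}64^{-j}<1$, both parts of (b) follow.

A token is buried only when its counter is below $20\delta_e$, and by (b) it receives gifts of at most $\delta_e$. Its counter therefore never exceeds $21\delta_e$. By \eqref{eq:counter} and (b), it stays within $3\delta_e+21\delta_e$ of $q_e$.

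Every jump of $e$ is caused by the retirement of a token $g$ no larger than its predecessor. The jump has length at most $25\delta_g<\delta_e$, so $e$ cannot land on its own owner. If $e$ still existed at time $t_e$, it would be on another walker within $25\delta_e$ of the owner, a contradiction. This proves (a).

\medskip\noindent\textbf{The size of a gift.}
Suppose that $e$ retires and uncovers $f$. Consider the merge at which $e$ became the predecessor of $f$. Let $u$ be the counter of $e$ just after it. Let $v$ be the position of $e$ at that moment if $e$ is a top, and its burial point otherwise. In both cases $e$ was a top at $v$ with counter $u$.

By (b), applied to both $f$ and $e$, the burial point of $f$ is within $2\delta_e$ of $v$. By \eqref{eq:counter}, the point $v$ is within $3\delta_e+u$ of $q_e$. So when $e$ retires, its owner is within $4\delta_e+u$ of $v$. Again by \eqref{eq:counter}, $e$ retires within $21\delta_e-u$ of $v$. The gift is therefore at most
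\[
2\delta_e+\min(4\delta_e+u,\ 21\delta_e-u)\le14.5\,\delta_e .
\]

By (a), every token retires, and it does so with counter at least $20\delta_e$. The counters receive at most $\ell$ from the motion of the walkers, and each token makes at most one gift. Hence $20\sum\delta_e\le\ell+14.5\sum\delta_e$, which gives $\sum\delta_e\le\ell/5$.
\end{proof}

\subsection{Local Scales of a Particle System}

Fix a particle system of length $\ell$ and a number $1\le b\le\min(2,k)$.

\begin{lemma}\label{lem:scales}
Let $\mathcal{E}$ be a set of triples $(p,s,t)$ with $s<t$, such that the intervals $[s,t)$ of triples with the same $p$ are disjoint. Then
\[
\sum_{(p,s,t)\in\mathcal{E}}w(p)\bigl(c_t(x_t(p))-100\,c_s(x_s(p))\bigr)\le300\,\mathrm{e}^2\ell .
\]
The same holds with $s$ and $t$ interchanged in the summand.
\end{lemma}
\begin{proof}
Make each particle $p$ a walker independently with probability $1-\mathrm{e}^{-w(p)}\le w(p)$. The walkers travel at most $\ell$ in expectation.

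For $e=(p,s,t)$ and $u\ge0$, let $X_e(u)$ be the event that $p$ is a walker, some other walker is within $u/100$ of it at time $s$, and no other walker is within $u$ of it at time $t$. This event implies $R_p(t)>u\ge100R_p(s)$. In each outcome, apply Lemma~\ref{lem:isolation} to the triples for which it occurs for some $u$. Taking expectations gives
\[
\sum_{e\in\mathcal{E}}\int_0^\infty\Pr[X_e(u)]\,du\le300\,\ell .
\]
Put $\alpha=y_t(\Ball(x_t(p),u))$ and $\alpha'=y_s(\Ball(x_s(p),u/100))$. A set of mass $m$ contains no walker with probability $\mathrm{e}^{-m}$. Therefore
\begin{align*}
\Pr[X_e(u)]&\ge\bigl(1-\mathrm{e}^{-w(p)}\bigr)\bigl(\mathrm{e}^{w(p)-\alpha}-\mathrm{e}^{w(p)-\alpha'}\bigr)^+\\
&\ge w(p)\bigl(\mathrm{e}^{-\alpha}-\mathrm{e}^{-\alpha'}\bigr)^+
\ \ge\ w(p)\,\mathrm{e}^{-b}\bigl((b-\alpha)^+-(b-\alpha')^+\bigr).
\end{align*}
Integrating over $u$ proves the first statement. Reversing time proves the second.
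\end{proof}

Next we replace each particle's position and scale by approximations that change rarely. For the rest of the paper, fix
\[
K=200,\qquad\kappa=10^5,\qquad L=\kappa K,\qquad\theta=\frac1{100L},\qquad\eps=\frac1{1000L^3}.
\]
At time $t$, particle $p$ carries a \textit{label}, consisting of an \textit{anchor} $a_t(p)\in\M$ and a \textit{scale} $\psi_t(p)\ge0$, such that
\begin{equation}\label{eq:label}
d(x_t(p),a_t(p))\le\eps\psi_t(p)\qquad\text{and}\qquad\psi_t(p)/K\le c_t(x_t(p))\le K\psi_t(p).
\end{equation}
The initial label is $(x_0(p),c_0(x_0(p)))$. At time $t\ge1$ the particle keeps its label if \eqref{eq:label} still holds. Otherwise it is \textit{reset} and takes the label $(x_t(p),c_t(x_t(p)))$. For $t\ge1$, the \textit{price} of the pair $(p,t)$ is $w(p)(\psi_{t-1}(p)+\psi_t(p))$.

\begin{lemma}\label{lem:reset}
The pairs $(p,t)$ such that $p$ is reset at time $t$ have total price $O(\ell)$.
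\end{lemma}
\begin{proof}
Consider a reset at time $t$ of a label assigned at time $s$. For each particle these intervals $[s,t)$ are disjoint.

Suppose that one of the old and new scales exceeds $K$ times the other. Then the larger minus $100$ times the smaller is at least a quarter of their sum. By Lemma~\ref{lem:scales}, such resets have total price $O(\ell)$.

In every other reset, the particle has moved more than $\eps$ times its old scale since time $s$. The price is then at most $(K+1)w(p)/\eps$ times this movement.
\end{proof}

\section{Fractional Solutions}

This section recalls the relaxation of~\cite{DEHLS} and the standard rounding of flows.

\subsection{Linear Program}

Let $\LP$ be the value of the following program. If the start is prescribed, we fix $y_0$ accordingly.
\[
\begin{aligned}
&\text{min.}&&\sum_{t=1}^T\sum_{v,v'}d(v,v')f_t(v,v')+2\sum_{t=1}^T\sum_{r,v}P_t(r)\,d(r,v)\,g_t(r,v)\\
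&\forall t\ge1,\ v&&\sum_{v'}f_t(v,v')=y_{t-1}(v),\qquad\sum_{v'}f_t(v',v)=y_t(v)\\
&\forall t\ge1,\ r,v&&\sum_{v'}g_t(r,v')=1,\qquad g_t(r,v)\le y_t(v)\\
&&&\sum_v y_0(v)=k,\qquad f,g,y\ge0 .
\end{aligned}
\]
For a fixed schedule $y$, the best choice of $f$ and $g$ has value
\begin{equation}\label{eq:lp}
\mov(y)+2\sum_{t=1}^T\sum_rP_t(r)\,c^1(r,y_t).
\end{equation}

\begin{lemma}[essentially~\cite{DEHLS}]\label{lem:lp}
$\LP\le3\OPT$.
\end{lemma}
\begin{proof}
Let $A_0,\ldots,A_T$ be the random configurations of an optimal online algorithm, so that $A_t$ contains $r_t$. Put $y_0=\E[A_0]$, and $y_t=\E[A_{t-1}]$ for $t\ge1$. By convexity, $\mov(y)\le\OPT$ and $c^1(r,y_t)\le\E[d(r,A_{t-1})]$. Since $r_t$ is independent of $A_{t-1}$,
\[
\sum_rP_t(r)\,c^1(r,y_t)\le\E[d(r_t,A_{t-1})]\le\E[d(A_{t-1},A_t)].
\]
Summing over $t$ shows that \eqref{eq:lp} is at most $3\OPT$.
\end{proof}

\subsection{Flow Rounding}

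\begin{lemma}\label{lem:flow}
Let $z$ be a rational schedule and $N\in\{1,2\}$. One can list in polynomial time a distribution over schedules $h$ with $\E[\mov(h)]\le\mov(z)$ such that, for all $t$ and $v$,
\[
Nh_t(v)\in\{\lfloor Nz_t(v)\rfloor,\lceil Nz_t(v)\rceil\}\qquad\text{and}\qquad\E[h_t(v)]=z_t(v).
\]
\end{lemma}
\begin{proof}
Take a layered network with a node for each pair $(v,t)$ and with all arcs between consecutive layers. Require a flow of value $Nk$ from layer $0$ to layer $T$ whose throughput at $(v,t)$ lies between $\lfloor Nz_t(v)\rfloor$ and $\lceil Nz_t(v)\rceil$. These flows form an integral polytope, which contains $N$ times the optimal transports of $z$. A rational point of this polytope can be written in polynomial time as a convex combination of vertices~\cite{GLS}. Divide the throughputs of these vertices by $N$.
\end{proof}

\section{From Fractional to Integral Schedules}

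Lemma~\ref{lem:flow} preserves mass that sits on one point, but it may empty a ball whose mass is spread out. We therefore concentrate the particles before applying it. We first show how to maintain groups of particles cheaply, and then carry out the two rounding stages.

\subsection{Maintaining Groups}

Fix a labeled particle system of length $\ell$. A \textit{tag} is a pair $(q,\sigma)$ with $q\in\M$ and $\sigma=c_s(q)$ for some time $s$. There are at most $n(T+1)$ tags. Given a parameter $\lambda>0$, we say that $p$ \textit{fits} $(q,\sigma)$ at time $t$ if
\[
d(a_t(p),q)\le\lambda\sigma\qquad\text{and}\qquad\sigma/\kappa\le\psi_t(p)\le\kappa\sigma .
\]

Fix $\lambda$, a threshold $m\in[1/2,2]$, and a set of allowed tags. We maintain disjoint \textit{groups} of particles, each with its own fixed tag. At time $0$, as long as the ungrouped particles fitting some allowed tag have mass at least $m-0.01$, we form a group from all of them. At each time $t\ge1$ we do the following.
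\begin{itemize}
\item[1.] Remove from its group every particle that is reset at time $t$.
\item[2.] Dissolve every group of mass less than $m-0.02$. Its members are \textit{released}.
\item[3.] As long as the ungrouped particles fitting some allowed tag have mass at least $m$, form a group from all of them.
\end{itemize}
The lower threshold at time $0$ is what lets us avoid an additive term.

\begin{lemma}\label{lem:groups}
The groups have the following properties.
\begin{enumerate}
\item At every time, each group has mass at least $m-0.02$, and its members fit its tag.
\item At every time, any set of particles of mass at least $m$ that all fit one allowed tag meets a group.
\item The pairs $(p,t)$ with $t\ge1$ at which $p$ joins or leaves a group have total price $O(\ell)$. The values $\sigma$ of the groups formed or dissolved at times $t\ge1$ sum to $O(\ell)$.
\end{enumerate}
\end{lemma}
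\begin{proof}
Parts (i) and (ii) hold by construction, since members never change their labels. For (iii), resets are covered by Lemma~\ref{lem:reset}.

A dissolved group with tag $(q,\sigma)$ has lost mass at least $0.01$ through resets, whose prices sum to at least $0.01\,\sigma/\kappa$. Each reset removes a particle from at most one group. So the values $\sigma$ of the dissolved groups sum to $O(\ell)$. A dissolution releases mass less than $2$, with scales at most $\kappa\sigma$, so the releases also have total price $O(\ell)$.

Now consider a group with tag $(q,\sigma)$ formed at time $t\ge1$. Call a member \textit{touched} if it has been reset or released at some time up to $t$. For a touched member, charge $w(p)\psi_t(p)$ to its latest reset or release, whose price is at least this amount. No pair is charged twice, because a particle is reset or released between any two joins. The charges therefore sum to $O(\ell)$ over all groups.

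The untouched members were ungrouped at the end of time $0$, and they fitted $(q,\sigma)$ then. So their mass is less than $m-0.01$, and the touched members have mass at least $0.01$. The charges of this group are thus at least $0.01\,\sigma/\kappa$, while the untouched members have $\sum w(p)\psi_t(p)\le2\kappa\sigma$. This bounds the sum of the values $\sigma$, and the sum of $w(p)\psi_t(p)$ over all joins, by $O(\ell)$. A join that is not also a reset has price $2w(p)\psi_t(p)$.
\end{proof}

The \textit{heavy groups} are those obtained with $\lambda=200$, $m=b-0.01$, and all tags allowed. They have mass at least $b-0.03$. By \eqref{eq:label}, a member $p$ of a heavy group with tag $(q,\sigma)$ has $\psi_t(p)=\Theta(\sigma)$ and $d(x_t(p),q)=O(\sigma)$.

\begin{lemma}\label{lem:heavy}
For every time $t$ and point $v$, some heavy group at time $t$ has a tag $(q,\sigma)$ with $d(v,q)+\sigma=O(c_t(v))$.
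\end{lemma}
\begin{proof}
Start at $v$. From the current point $v'$, move to any point $v''\in\Ball(v',100c_t(v'))$ with $c_t(v'')<c_t(v')/2$, as long as one exists. Since $\M$ is finite, we stop at some point $q_0$. Put $\sigma_0=c_t(q_0)$. Then $\sigma_0\le c_t(v)$ and $d(v,q_0)\le200c_t(v)$.

By the stopping rule and \eqref{eq:lip}, $c_t$ lies between $\sigma_0/2$ and $201\sigma_0$ on $\Ball(q_0,100\sigma_0)$. By \eqref{eq:label}, all particles in this ball fit $(q_0,\sigma_0)$. By \eqref{eq:markov}, they have mass at least $m$. So one of them belongs to a heavy group, say with tag $(q,\sigma)$. As this particle fits both tags, $\sigma\le\kappa^2\sigma_0$ and $d(q,q_0)\le200(\sigma+\sigma_0)$.
\end{proof}

\subsection{Integrals Are Almost as Strong as Half-Integrals}

\begin{lemma}\label{lem:integral}
Given a half-integral schedule $h$, one can compute in polynomial time an integral schedule $B$ with $\mov(B)=O(\mov(h))$ such that $d(v,B_t)=O(u)$ whenever $h_t(\Ball(v,u))\ge1$. If $h_0$ is integral, then $B_0=h_0$.
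\end{lemma}
\begin{proof}
Represent $h$ by $2k$ particles of mass $1/2$, with length $\ell=\mov(h)$, and take $b=1$. Define new positions by $x'_t(p)=q$ if $p$ is in a heavy group with tag $(q,\sigma)$ at time $t$, and $x'_t(p)=x_t(p)$ otherwise. Then $d(x'_t(p),x_t(p))=O(\psi_t(p))$, and so
\begin{equation}\label{eq:step}
d(x'_{t-1}(p),x'_t(p))\le d(x_{t-1}(p),x_t(p))+O(\psi_{t-1}(p)+\psi_t(p)).
\end{equation}
Unless $p$ joins or leaves a group at time $t$, it either stays put or moves as before, and the last term is not needed. By Lemma~\ref{lem:groups}, the schedule $z$ induced by $x'$ has $\mov(z)=O(\ell)$.

Apply Lemma~\ref{lem:flow} to $z$ with $N=1$, and let $B$ be the listed schedule of least movement. A heavy group has mass at least $0.97$, and hence at least $1$ by half-integrality. So $B_t$ has a server at the point $q$ of its tag. If $h_t(\Ball(v,u))\ge1$, then $c_t(v)\le u$ by \eqref{eq:upper}, and Lemma~\ref{lem:heavy} gives $d(v,B_t)=O(u)$.

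If $h_0$ is integral, all scales are $0$ at time $0$. Then $z_0=h_0$, and so $B_0=h_0$.
\end{proof}

\subsection{Half-Integrals Are Almost as Strong as Fractionals}

The remaining stage needs more care, because a ball of mass $1-\eta$ may be left short of a full server only with probability $O(\eta)$.

\begin{lemma}\label{lem:half}
Let $k\ge2$. For an absolute constant $C'$, given a rational schedule $y$, one can list in polynomial time a distribution over half-integral schedules $h$ such that $\E[\mov(h)]=O(\mov(y))$ and, for all $t$, $v$, and $u\ge0$,
\begin{equation}\label{eq:half}
\Pr\bigl[h_t(\Ball(v,C'u))<1\bigr]\le10\,\bigl(1-y_t(\Ball(v,u))\bigr)^+ .
\end{equation}
If $y_0$ is integral, then $h_0=y_0$.
\end{lemma}

Represent $y$ by a particle system of length $\ell=\mov(y)$, and take $b=1.6$. Besides the heavy groups, we run a second, separate copy of the grouping procedure with $\lambda=2\eps\kappa$ and $m=0.9$, allowing the tags with $\sigma>0$. We call its groups \textit{cores}. The \textit{cell} at time $t$ of a core with tag $(q,\sigma)$ is
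\[
U_t=\{p:\ d(a_t(p),q)\le\theta\sigma\}.
\]
It contains the core, so its mass is at least $0.88$.

\begin{lemma}\label{lem:cells}
The following hold at every time $t$.
\begin{enumerate}
\item A cell with tag $(q,\sigma)$ has mass less than $1.6$. Its particles satisfy $d(x_t(p),q)\le2\theta\sigma$ and $\psi_t(p)=\Theta(\sigma)$.
\item The cells of distinct cores are disjoint.
\item If $y_t(\Ball(v,u))\ge0.9$ and $u<\eps c_t(v)$, then some cell contains all particles in $\Ball(v,u)$, and its tag satisfies $d(v,q)\le\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a core with tag $(q,\sigma)$. By \eqref{eq:label}, each member $p$ satisfies $d(x_t(p),q)\le3\eps\kappa\sigma\le\theta\sigma$ and $\sigma/L\le c_t(x_t(p))\le L\sigma$. By \eqref{eq:lip},
\begin{equation}\label{eq:cq}
\sigma/(2L)\le c_t(q)\le2L\sigma .
\end{equation}
Since $1.6\cdot3\theta<1/(2L)$, inequality \eqref{eq:upper} gives
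\begin{equation}\label{eq:light}
y_t(\Ball(q,3\theta\sigma))<1.6 .
\end{equation}
For an arbitrary particle $p$, put $D=d(x_t(p),q)$. By \eqref{eq:label}, \eqref{eq:lip}, and \eqref{eq:cq},
\[
d(x_t(p),a_t(p))\le\eps K(2L\sigma+2D)\le\theta\sigma/3+D/3 .
\]
Hence $p\in U_t$ implies $D\le2\theta\sigma$, and $D\le\theta\sigma/2$ implies $p\in U_t$. For $p\in U_t$ we also get $\sigma/(4L)\le c_t(x_t(p))\le3L\sigma$. Together with \eqref{eq:light} and \eqref{eq:label}, this proves (i).

For (ii), suppose that this cell meets the cell of another core with tag $(q',\sigma')$, where we may assume $\sigma'\le\sigma$. Then $d(q,q')\le2\theta\sigma$, so both cores lie in $\Ball(q,3\theta\sigma)$. They are disjoint and have total mass at least $1.76$, contradicting \eqref{eq:light}.

For (iii), put $\sigma_0=c_t(v)>0$. On $\Ball(v,u)$ the function $c_t$ lies between $\sigma_0/2$ and $2\sigma_0$. So every particle there has scale between $\sigma_0/\kappa$ and $\kappa\sigma_0$, and its anchor is within $2\eps\kappa\sigma_0$ of $v$. In other words, it fits $(v,\sigma_0)$. By Lemma~\ref{lem:groups}(ii), one of these particles belongs to a core, say with tag $(q,\sigma)$, and then $\sigma_0\le\kappa^2\sigma$. Every point of $\Ball(v,u)$ is within
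\[
2u+3\eps\kappa\sigma\le5\eps\kappa^2\sigma\le\theta\sigma/2
\]
of $q$. All particles in the ball therefore belong to the cell.
\end{proof}

We will collapse each cell to a slowly moving median. For a core with tag $(q,\sigma)$, define
\[
F_t(\mu)=\sum_{p\in U_t}w(p)\,d(x_t(p),\mu)\qquad\text{for }\mu\in\Ball(q,\sigma).
\]
At the time $t$ when the core is formed, its \textit{median} $\mu_t$ is a minimizer of $F_t$. At later times, $\mu_t$ is a minimizer of $d(\mu,\mu_{t-1})+10F_t(\mu)$. In both cases $\mu$ ranges over $\Ball(q,\sigma)$.

\begin{lemma}\label{lem:median}
The medians of all cores travel a total distance $O(\ell)$. In the situation of Lemma~\ref{lem:cells}(iii), the median of the cell satisfies $d(v,\mu_t)\le32u$.
\end{lemma}
\begin{proof}
Consider a core that exists at times $t_0,\ldots,t_1$. For $t_0<t\le t_1$, put $\Delta_t=\max_\mu|F_t(\mu)-F_{t-1}(\mu)|$. Comparing $\mu_t$ with the candidate $\mu_{t-1}$ gives
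\[
d(\mu_t,\mu_{t-1})\le10\bigl(F_{t-1}(\mu_{t-1})-F_t(\mu_t)+\Delta_t\bigr).
\]
Also $F_{t_0}(\mu_{t_0})\le F_{t_0}(\mu_{t_1})\le F_{t_1}(\mu_{t_1})+\sum_t\Delta_t$. So this median travels at most $20\sum_t\Delta_t$. By Lemma~\ref{lem:cells}(i),
\[
\Delta_t\le\sum_{p\in U_{t-1}\cap U_t}w(p)\,d(x_{t-1}(p),x_t(p))+2\sigma\,w(U_{t-1}\triangle U_t).
\]
A particle in the symmetric difference has changed its anchor. It was therefore reset at time $t$, at a price of $\Omega(w(p)\sigma)$. Since the cells are disjoint, each pair $(p,t)$ is counted for at most two cores. Lemma~\ref{lem:reset} now gives the first statement.

For the second, put $D=d(v,\mu_t)$. The choice of $\mu_t$ and the triangle inequality give $10F_t(\mu_t)\le10F_t(v)+D$. The particles in $\Ball(v,u)$ have mass between $0.9$ and $1.6$, and the rest of the cell has mass at most $0.7$. Thus
\[
F_t(\mu_t)-F_t(v)\ge0.9D-3.2u-0.7D .
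\]
It follows that $2D-32u\le D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:half}]
Define new positions as follows. If $p$ lies in a cell at time $t$, let $x'_t(p)$ be the median of that cell. Otherwise, if $p$ lies in a heavy group with tag $(q,\sigma)$, let $x'_t(p)=q$. Otherwise let $x'_t(p)=x_t(p)$. In all cases $d(x'_t(p),x_t(p))=O(\psi_t(p))$, so \eqref{eq:step} holds. Let $z$ be the schedule induced by $x'$, and obtain $h$ from Lemma~\ref{lem:flow} with $N=2$.

\medskip\noindent\textbf{Movement.}
Call a pair $(p,t)$ with $t\ge1$ \textit{busy} if at time $t$ the particle is reset, or joins or leaves a heavy group. Call it busy also if $p$ lies in the first cell of a core formed at time $t$, or in the last cell of a core dissolved at time $t$.

By Lemma~\ref{lem:cells}(i), the formation or dissolution of a core with tag $(q,\sigma)$ accounts for price $O(\sigma)$, apart from resets. By Lemmas~\ref{lem:reset} and~\ref{lem:groups}, the busy pairs have total price $O(\ell)$. By \eqref{eq:step}, they contribute $O(\ell)$ to the length of $x'$.

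At any other pair, the particle stays put, moves as it does under $x$, or follows a median. Cells have mass less than $1.6$, so Lemma~\ref{lem:median} gives $\mov(z)=O(\ell)$.

\medskip\noindent\textbf{Service.}
Put $\alpha=y_t(\Ball(v,u))$. If $\alpha<0.9$, then \eqref{eq:half} is trivial, so assume $\alpha\ge0.9$.

Suppose first that $u<\eps c_t(v)$. By Lemmas~\ref{lem:cells} and~\ref{lem:median}, there is a point $\mu$ with $d(v,\mu)\le32u$ and $z_t(\mu)\ge\alpha$. If $z_t(\mu)\ge1$, then $h_t(\mu)\ge1$ always. Otherwise $h_t(\mu)$ takes values in $\{1/2,1\}$ and has mean $z_t(\mu)$. It is then less than $1$ with probability $2(1-z_t(\mu))\le2(1-\alpha)$.

Suppose next that $u\ge\eps c_t(v)$. By Lemma~\ref{lem:heavy}, there is a heavy group $G$ with tag $(q,\sigma)$ and $d(v,q)+\sigma=O(u)$. All its members have $d(x'_t(p),v)=O(u)$. Consider the following disjoint sets of particles: each cell that meets $G$, and the part of $G$ outside all cells. Under $x'_t$, each of these sets sits on a single point within $O(u)$ of $v$. Since $2h_t\ge\lfloor2z_t\rfloor$ and the floor is superadditive, it suffices to show that
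\[
\sum_S\lfloor2w(S)\rfloor\ge2,
\]
where $S$ ranges over these sets. If at least two cells meet $G$, this holds because each has mass at least $0.88$. Otherwise there are at most two sets, of total mass at least $w(G)\ge1.57$. The sum is then an integer greater than $3.14-2$. So in this case $h_t(\Ball(v,C'u))\ge1$ always, for a suitable constant $C'\ge32$.

\medskip\noindent\textbf{The start.}
Let $y_0$ be integral. If $y_0(v)=1$, then \eqref{eq:half} with $u=0$ gives $h_0(v)\ge1$. If $y_0(v)\ge2$, the particles at $v$ have scale $0$ and are not displaced, so again $h_0(v)\ge y_0(v)$. Both configurations have mass $k$, so they are equal.

\medskip
Finally, there are polynomially many particles and tags, and the labels, groups, and medians are found by direct search. The construction therefore takes polynomial time.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
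If $k=1$, represent $y$ by particles and follow particle $p$ with probability $w(p)$. This satisfies all three statements.

If $k\ge2$, apply Lemma~\ref{lem:half}, and then apply Lemma~\ref{lem:integral} to each listed schedule $h$. Statements (i) and (iii) follow at once. Whenever $h_t(\Ball(v,C'u))\ge1$, we have $d(v,B_t)\le Cu$ for a large enough absolute constant $C$. So \eqref{eq:half} implies (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:median}]
Solve the linear program, and round its optimal schedule $y$ by Theorem~\ref{thm:round}. Integrating (ii) over $u$ gives
\[
\E[d(v,B_t)]\le10C\,c^1(v,y_t)\qquad\text{for all $v$ and $t$.}
\]
By (i) and \eqref{eq:lp}, the expectation of \eqref{eq:cost} is at most $10C\cdot\LP$. By Lemma~\ref{lem:lp}, this is at most $30C\cdot\OPT$. Evaluate \eqref{eq:cost} for every listed schedule, and run the non-adaptive algorithm of the best one. By (iii), it respects a prescribed start. This proves Theorem~\ref{thm:main}.

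For Corollary~\ref{cor:median}, use the coefficients $\beta$ and $\omega_t(r)$ in the objective of the linear program, in place of $1$ and $2P_t(r)$. The program is then a relaxation of the problem, and the same rounding loses a factor of at most $10C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBMN} N.~Bansal, N.~Buchbinder, A.~Madry, and J.~Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. \emph{J. ACM}, 62(5), 2015.

\bibitem{BCR} S.~Bubeck, C.~Coester, and Y.~Rabani. The randomized $k$-server conjecture is false! In \emph{STOC}, 2023.

\bibitem{BLY} N.~Buchbinder, R.~Levin, and Y.~Yang. Competitively consistent clustering. arXiv:2508.10800, 2025.

\bibitem{CGTS} M.~Charikar, S.~Guha, \'E.~Tardos, and D.~B. Shmoys. A constant-factor approximation algorithm for the $k$-median problem. \emph{J. Comput. Syst. Sci.}, 65(1), 2002.

\bibitem{Chr} D.~Christou. The competitive ratio of stochastic $k$-server. arXiv:2612.11992, 2026.

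\bibitem{CC} C.~Coester and R.~Cosson. Randomized $k$-server in polynomial time. In \emph{ICALP}, 2026. arXiv:2605.01497.

\bibitem{CKZ} C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.

\bibitem{CL} R.~Cogill and S.~Lall. On decentralized policies for the stochastic $k$-server problem. arXiv:math/0605188, 2006.

\bibitem{DEHLS} S.~Dehghani, S.~Ehsani, M.~Hajiaghayi, V.~Liaghat, and S.~Seddighin. Stochastic $k$-server: How should Uber work? In \emph{ICALP}, 2017. arXiv:1705.05755.

\bibitem{DLR} S.~Deng, J.~Li, and Y.~Rabani. Approximation algorithms for clustering with dynamic points. arXiv:2006.14403, 2020.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. In \emph{STOC}, 2003.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

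\bibitem{JMS} K.~Jain, M.~Mahdian, and A.~Saberi. A new greedy approach for facility location problems. In \emph{STOC}, 2002.

\bibitem{KP} E.~Koutsoupias and C.~H. Papadimitriou. On the $k$-server conjecture. \emph{J. ACM}, 42(5), 1995.

\bibitem{KLNP} R.~Kumar, R.~Levin, J.~Naor, and D.~Panigrahi. The randomized $k$-server conjecture is true, for i.i.d.\ requests. arXiv:2612.20155, 2026.

\bibitem{Lee} J.~R. Lee. Fusible HSTs and the randomized $k$-server conjecture. In \emph{FOCS}, 2018. (The general competitive bound claimed there was later withdrawn.)

\bibitem{MMS} M.~S. Manasse, L.~A. McGeoch, and D.~D. Sleator. Competitive algorithms for server problems. \emph{J. Algorithms}, 11(2), 1990.

\bibitem{MP} R.~R. Mettu and C.~G. Plaxton. The online median problem. \emph{SIAM J. Comput.}, 32(3), 2003.

\bibitem{OAI1} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, \texttt{github.com/openai/math}, 2026.

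\bibitem{OAI2} OpenAI. Uniform computation of the squared-logarithmic $k$-server bound. Preprint, \texttt{github.com/openai/math}, 2026.

\end{thebibliography}

\end{document}
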